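\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cr}{cr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The transition from quasi-periodicity to chaos]{The critical exponent of the transition\\ from quasi-periodicity to chaos}
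\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth monotone family of circle maps that loses invertibility through a critical point of odd order. We prove that, at distance $\eps$ from the critical line, the quasi-periodic parameters have measure $\eps^{\beta+o(1)}$, where $\beta>0$ depends only on the order. This law was found numerically by Jensen, Bak and Bohr. On the other side of the line, the parameters with positive topological entropy obey the same law, with the same exponent.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{unfolding} is a smooth two-parameter family $f_{\omega,\eps}$ of degree one circle maps, increasing in $\omega$, which consists of diffeomorphisms for $\eps>0$, of critical circle maps for $\eps=0$, and of non-invertible maps for $\eps<0$ (see Definition \ref{defunf}). The model is Arnold's family
$$f_{\omega,\eps}(x)=x+\omega-\frac{1-\eps}{2\pi}\sin(2\pi x).$$
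For $\eps\geq0$ let $Q(\eps)$ be the set of $\omega\in\R/\Z$ for which the rotation number is irrational. By Arnold \cite{arnold} and Herman \cite{hermanleb} it has positive measure when $\eps>0$, while \'Swi\c{a}tek \cite{swiatek} showed that $Q(0)$ has measure zero. For $\eps<0$ let $H(\eps)$ be the set of $\omega\in\R/\Z$ with positive topological entropy, and let $R(\eps)\subset H(\eps)$ be the set where the rotation interval is not a point.

In the early eighties Jensen, Bak and Bohr \cite{jbb} found numerically that the measure of $Q(\eps)$ vanishes like a power $\eps^\beta$, as the order parameter of a phase transition does. Their computations, and those of Ecke, Farmer and Umberger \cite{efu}, give values of $\beta$ between $0.31$ and $0.34$ for a cubic critical point. The renormalization picture of \cite{fks} and \cite{orss} suggests that the exponent should not depend on the family. We prove that the exponent exists, that it is universal, and that it also governs the onset of chaos:

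\begin{maintheorem}[Universal exponent]\label{thmA}
For each $d\geq1$ there is a number $\beta=\beta(d)\in(0,\infty)$ such that every unfolding of criticality $2d+1$ has the following properties.
\begin{enumerate}
\item $|Q(\eps)|=\eps^{\beta+o(1)}$ as $\eps\to0^+$.
\item Both $|H(\eps)|$ and $|R(\eps)|$ are equal to $|\eps|^{\beta+o(1)}$ as $\eps\to0^-$.
\item For $\eps<0$, and for $\omega$ outside a set of measure $|\eps|^{\beta+o(1)}$, every orbit of $f_{\omega,\eps}$ converges to a periodic orbit.
\end{enumerate}
\end{maintheorem}

Corollary \ref{formula} expresses $\beta$ as the abscissa of convergence of a series over the mode-locking intervals of the critical line.

The critical line itself has been studied in depth. The geometry of its mode-locking intervals was described by Khanin \cite{khanin} and by Graczyk and \'Swi\c{a}tek \cite{gs}. Hyperbolicity of renormalization was proved by Yampolsky \cite{yam}. Rigidity was proved for analytic maps by de Faria and de Melo \cite{dfdm1,dfdm2}, Khmelev and Yampolsky \cite{ky} and Khanin and Teplinsky \cite{kt}, and for $C^4$ maps by Guarino, Martens and de Melo \cite{gmm}. Off the critical line, the closest work is that of Goncharuk and Yampolsky \cite{gy}, who study renormalization on a space containing both analytic diffeomorphisms and cubic critical maps, and apply it to the smoothness of individual irrational tongues. To our knowledge, no rate of decay had been proved for $|Q(\eps)|$ or $|H(\eps)|$, even in Arnold's family.

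\begin{remark}
We do not compute $\beta$, and we do not know whether the factor $|\eps|^{o(1)}$ can be replaced by a bounded one. The chaos in Theorem \ref{thmA} is topological. Our upper bound applies to the parameters having an absolutely continuous invariant measure of positive entropy, but we do not prove a matching lower bound for them.
\end{remark}

The same method applies to a single rotation number. For an irrational $\theta\in(0,1)$ and $\eps<0$, the parameters $\omega$ whose rotation interval contains $\theta$ form an interval $\Omega_\theta(\eps)$, see \cite{boyland} and \cite{mt}.

\begin{maintheorem}[Opening of irrational tongues]\label{thmB}
For each $d\geq1$ and each quadratic irrational $\theta\in(0,1)$ there is a number $\kappa=\kappa(d,\theta)>0$ such that every unfolding of criticality $2d+1$ satisfies $|\Omega_\theta(\eps)|=|\eps|^{\kappa+o(1)}$ as $\eps\to0^-$.
\end{maintheorem}

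\subsection{Strategy of the proof of Theorem \ref{thmA}}
Put $s=|\eps|^{1/2d}$. At distances from the origin much larger than $s$, the map $f_{\omega,\eps}$ behaves like a critical circle map. We follow two numbers through its renormalizations: the size $\ell_n$ of the $n$-th domain of renormalization, and the sum $\Sigma_n$ of the reciprocal lengths of its iterates. A \emph{cylinder} is a parameter interval on which the first $n$ partial quotients of the rotation number are prescribed. We combine three facts:
\begin{enumerate}
\item A cylinder has length comparable to $1/\Sigma_n$, uniformly in $s$ (Proposition \ref{lengths}).
\item Once $\ell_n$ is small compared to $s$, a definite part of the cylinder is quasi-periodic if $\eps>0$, and the whole cylinder is chaotic if $\eps<0$. As long as $\ell_n$ is large compared to $s$, the mode-locking intervals carry only periodic behaviour (Propositions \ref{kam}, \ref{chaos} and \ref{locked}).
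\item The \emph{key lemma} (Lemma \ref{key}): while $\ell_n$ is large compared to $s$, the growth of $\ell_n^{-1}$ and $\Sigma_n$ along a block of partial quotients depends only on the block, up to a subexponential error.
\end{enumerate}

The third fact carries the main difficulty. It takes about $\log(1/s)$ renormalizations to reach the scale $s$. Real bounds lose a constant factor at each of them, and this loss changes the exponent. The rigidity theorem of \cite{gmm} has no such loss, but it concerns two fixed maps which are exactly critical, whereas we must treat all rotation numbers at once, for maps which are not critical. We therefore apply it only to limits of renormalizations, and recover uniformity on average by a covering argument.

\begin{remark}
Several steps adapt known arguments, and we give proofs because we need constants that do not depend on $s$. The real bounds follow Herman and \'Swi\c{a}tek (see \cite{swiatek} and \cite{dfg}). On the critical line, estimates of the kind given in Section \ref{families} go back to \cite{swiatek}, \cite{khanin} and \cite{gs}, and smooth bounds for renormalizations to \cite{dfdm1}. The use of the Schwarzian derivative in Section \ref{quasi} comes from Yoccoz \cite{yoccozdiff}. The covering argument is the one used by Katznelson and Weiss \cite{kw} to prove ergodic theorems.
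\end{remark}

Section \ref{prel} collects the results that we quote. Section \ref{bounds} introduces \emph{admissible} maps and proves real bounds for them. The key lemma is stated in Section \ref{scalings} and proved in Section \ref{limits}. Section \ref{families} passes to parameter space, and Sections \ref{quasi} and \ref{secchaos} treat the two sides of the critical line. Theorems \ref{thmA} and \ref{thmB} are proved in Sections \ref{exponent} and \ref{tongues}. Appendix \ref{app} contains a cross-ratio inequality used in Section \ref{bounds}.

Circle maps are represented by lifts $f:\R\to\R$ with $f(x+1)=f(x)+1$, and $\rho(f)$ is the rotation number of a non-decreasing lift. We write $\|x\|$ for the distance from $x$ to $\Z$, $|E|$ for Lebesgue measure, and $Sf$ for the Schwarzian derivative. The letters $K$, $c$ and $\gamma$ denote positive constants, with $\gamma<1$, which may change from line to line. They never depend on $s$ or on the level of renormalization, nor, except in Section \ref{tongues}, on the rotation number. We write $X\asymp Y$ when $cY\leq X\leq KY$.

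\section{Preliminaries}\label{prel}

\begin{definition}\label{defunf}
A \emph{critical circle map} of criticality $2d+1$ is a $C^\infty$ circle map $g$ with $Dg>0$ outside $\Z$ and $g(x)=g(0)+Ax^{2d+1}+O(x^{2d+2})$ for some $A>0$. An \emph{unfolding} of criticality $2d+1$ is a family of circle maps $f_{\omega,\eps}$, defined for $\omega\in\R$ and small $|\eps|$, of class $C^\infty$ in $(\omega,\eps,x)$, such that:
\begin{enumerate}
\item $f_{\omega+1,\eps}=f_{\omega,\eps}+1$ and $\partial_\omega f_{\omega,\eps}>0$;
\item each $f_{\omega,0}$ is a critical circle map of criticality $2d+1$;
\item $\partial_\eps Df_{\omega,\eps}(0)>0$ at $\eps=0$.
\end{enumerate}
\end{definition}

\subsection{Cells}
Let $f$ be a homeomorphism conjugate to the rotation by an irrational number $\rho=[a_1,a_2,\dots]\in(0,1)$, and let $\mu$ be its invariant probability measure, lifted to $\R$. Let $p_n/q_n=[a_1,\dots,a_n]$, with $p_{-1}=q_0=1$ and $q_{-1}=p_0=0$. For $n\geq0$, the interval $J_n(x)$ with endpoints $x$ and $f^{q_{n-1}}(x)-p_{n-1}$ is called a \emph{cell of level $n$}. We put
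$$J_n=J_n(0),\qquad\lambda_n(x)=|J_n(x)|,\qquad\ell_n=|J_n|,\qquad\Sigma_n=\sum_{k=1}^{q_n}\frac1{|f^k(J_n)|}\,.$$
In particular $\lambda_0\equiv1$. We use the following standard facts about rotations.
\begin{itemize}
\item The cells of level $n$ are the intervals of $\mu$-measure $\alpha_n=|q_{n-1}\rho-p_{n-1}|$. One has $1/(2q_n)<\alpha_n\leq1/q_n$ and $\alpha_n=a_{n+1}\alpha_{n+1}+\alpha_{n+2}$.
\item Any $q_n$ consecutive points of an orbit cut the circle into arcs of measure between $\alpha_n$ and $2\alpha_n$. The number of these points in an arc $I$ differs from $q_n\mu(I)$ by at most $2$.
\item For $n\geq2$, the first return map to $W_n=J_n\cup J_{n+1}$ is $f^{q_n}-p_n$ on $J_n$ and $f^{q_{n-1}}-p_{n-1}$ on $J_{n+1}$.
\end{itemize}

\subsection{Commuting pairs and rigidity}
The \emph{$n$-th renormalization} of $f$ is the pair of return maps just described, conjugated by the linear map that sends $J_n$ to $[0,1]$. A \emph{critical commuting pair} will mean a pair $(\eta,\xi)$ of increasing $C^\infty$ maps, defined near $[0,1]$ and near $[\eta(0),0]$ respectively, with $\eta(0)<0$ and $\xi(0)=1$. They are required to commute near $0$ and to have $0$ as their only critical point, of order $2d+1$. The \emph{period} of the pair is the integer $a\geq1$ with $\eta^{a+1}(1)<0\leq\eta^a(1)$, if there is one. Its renormalization is the rescaled pair formed by $\eta^a\circ\xi$ and $\eta$.

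Identifying neighbourhoods of $\eta(0)$ and $1$ by means of $\eta^{-1}\circ\xi$ turns $[\eta(0),1]$ into a smooth circle, and turns the pair into a smooth homeomorphism with one critical point \cite[Section 5]{gmm}. If the pair is infinitely renormalizable, the rotation number of this homeomorphism is irrational and is determined by the sequence of periods.

\begin{theorem}[Guarino--Martens--de Melo {\cite[Theorem A]{gmm}}]\label{rigid}
Consider two $C^4$ circle homeomorphisms, each with a single critical point. If the critical points have the same odd order, and the rotation numbers are equal and irrational, then the conjugacy matching the critical points is a $C^1$ diffeomorphism.
\end{theorem}

All that we need is the following consequence.

\begin{coro}\label{bilip}
Two infinitely renormalizable critical commuting pairs with the same sequence of periods are conjugate by a bi-Lipschitz homeomorphism fixing $0$.
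\end{coro}

\subsection{Non-invertible maps}
For a continuous circle map $G$ of degree one put $G^+(x)=\max_{y\leq x}G(y)$ and $G^-(x)=\min_{y\geq x}G(y)$. Both maps are non-decreasing. The \emph{rotation interval} of $G$, which is the set of rotation numbers of its orbits, equals $[\rho(G^-),\rho(G^+)]$. If it is not a point, then $G$ has positive topological entropy. For both facts see \cite[Sections 3.7 and 4.7]{alm}.

\subsection{Technical tools}
Let $M$ be an interval compactly contained in the interior of an interval $T$, and let $L$ and $R$ be the components of $T\setminus M$. Put
$$\Cr(M,T)=\frac{|M||T|}{|L||R|}\,,\qquad\text{so that}\qquad1+\Cr(M,T)=\frac{|L\cup M||M\cup R|}{|L||R|}\,.$$
Diffeomorphisms with non-positive Schwarzian derivative do not decrease $\Cr$.

\begin{theorem}[Koebe's principle, {\cite[Theorem IV.1.2]{dmvs}}]\label{koebe}
Let $F$ be a $C^1$ diffeomorphism on $T$, let $M\subset T$ and let $\delta>0$. Suppose that $\Cr(F(M'),F(T'))\geq\delta\Cr(M',T')$ for all $M'\subset T'\subset T$, and that both components of $F(T\setminus M)$ have length at least $\delta|F(M)|$. Then $DF(x)/DF(y)$ is bounded for $x,y\in M$ by a constant depending only on $\delta$.
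\end{theorem}

\begin{lemma}[Yoccoz's lemma, {\cite[Section 4.1 and Appendix B]{dfdm1}}, \cite{dfg}]\label{yoccoz}
Let $V_0,\dots,V_a$ be consecutive intervals, and let $F$ be an increasing $C^3$ diffeomorphism on $V=V_0\cup\dots\cup V_{a-1}$ with $SF<0$ and $F(V_i)=V_{i+1}$. If $|V_0|$ and $|V_{a-1}|$ are at least $\delta|V|$, then $|V_i|\asymp|V|/\min\{i+1,a-i\}^2$ for $0\leq i<a$, with constants depending only on $\delta$.
\end{lemma}

\section{Admissible maps and real bounds}\label{bounds}

Fix $d\geq1$, a $C^\infty$-compact set $\mathcal G$ of critical circle maps of criticality $2d+1$, and positive numbers $M_0,M_1,\dots$. Our constants may depend on these data.

\begin{definition}\label{defadm}
A $C^\infty$ circle homeomorphism $f$ is \emph{admissible}, with \emph{core} $s\in[0,1/2]$, if there is $g\in\mathcal G$ such that for all $x\notin\Z$ and all $k\geq1$:
$$Df(x)\geq\frac{(\|x\|+s)^{2d}}{M_0}\qquad\text{and}\qquad\big|D^k(f-g)(x)\big|\leq M_k\,s^{2d}\,(\|x\|+s)^{1-k}.$$
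We call $f$ \emph{irrational} if moreover $\rho(f)\in(0,1)\setminus\Q$.
\end{definition}

Given an unfolding, we can choose the data so that all the maps $f_{\omega,\eps}$ with small $\eps\geq0$ are admissible, with core $\eps^{1/2d}$. Irrational maps are conjugate to rotations, by Denjoy's theorem if $s>0$ and by Yoccoz's theorem \cite{yoccoz} if $s=0$.

It is immediate from the definition that, for $k\geq0$,
\begin{equation}\label{symbol}
Df(x)\asymp(\|x\|+s)^{2d},\qquad\frac{|D^2f(x)|}{Df(x)}\leq\frac{K}{\|x\|+s}\,,\qquad|D^kSf(x)|\leq\frac{K_k}{(\|x\|+s)^{k+2}}\,.
\end{equation}
Also $Sg(x)=-2d(d+1)\|x\|^{-2}+O(\|x\|^{-1})$, and $|Sf-Sg|\leq Ks^{2d}\|x\|^{-2d-2}$ where $\|x\|\geq s$. Hence there is a constant $L_0$ such that
\begin{equation}\label{negative}
Sf(x)\leq K-\|x\|^{-2}\qquad\text{whenever }\|x\|>L_0s.
\end{equation}

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}[Cross-ratio inequality]\label{cri}
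Let $f$ be admissible and $M\subset T$. Suppose that $T,f(T),\dots,f^{k-1}(T)$ cover no point of the circle more than $A$ times. Then, with $c=c(A)$:
\begin{enumerate}
\item $1+\Cr(f^k(M),f^k(T))\geq c\,\big(1+\Cr(M,T)\big)$;
\item if none of those intervals meets $\Z$, then $\Cr(f^k(M),f^k(T))\geq c\,\Cr(M,T)$.
\end{enumerate}
\end{lemma}

For the rest of this section $f$ is irrational, and $x_k=f^k(x)$. The covering hypothesis of Lemma \ref{cri} holds whenever $q_n\mu(T)$ and $k/q_n$ are bounded.

\begin{lemma}[Real bounds]\label{real}
If $\mu[x,y]\leq A/q_n$, then $\lambda_n(x)\asymp\lambda_n(y)$ and $|x-y|\leq K\lambda_n(x)$, with constants depending on $A$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{real}]
Let $n\geq1$. It is enough to show that adjacent cells of level $n$ have comparable lengths, because $[x,y]\cup J_n(y)$ is covered by a bounded chain of adjacent cells containing $J_n(x)$.

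For a cell $J$ let $\widehat J$ be its union with the two adjacent cells, and let $\sigma(J)=1+\Cr(J,\widehat J\,)$. A bound on $\sigma(J)$ means exactly that $|J|$ is at most a constant times the length of either neighbour. By Lemma \ref{cri} we have $\sigma(J)\leq K\sigma(f^k(J))$ for $0\leq k\leq2q_n$.

Let $J^*$ be a shortest cell, so that $\sigma(J^*)\leq4$. The cells $J^*$, $f^{-q_{n-1}}(J^*)$ and $f^{-2q_{n-1}}(J^*)$ are consecutive on the circle and have bounded $\sigma$, so their union $V$ has length at most $K|J^*|$. By minimality of $|J^*|$, every cell contained in $V$ has bounded $\sigma$. Finally, every cell is mapped into $V$ by some $f^k$ with $0\leq k<q_n$. Thus $\sigma$ is bounded on all cells.
\end{proof}

We record four consequences. A cell of level $n$ contains two adjacent cells of level $n+2$, and is covered by $a_{n+1}+1$ cells of level $n+1$. Therefore
\begin{gather}
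\lambda_{n+j}\leq K\gamma^j\lambda_n\qquad\text{for all }j\geq0,\label{decay}\\
\lambda_{n+1}\geq c(A)\,\lambda_n\qquad\text{if }a_{n+1}\leq A.\label{boundedstep}
\end{gather}
The interval between $x$ and the nearest integer either contains a cell with endpoint $x$, or has measure less than $\alpha_n$. Therefore
\begin{equation}\label{whitney}
\lambda_n(x)\leq K(\|x\|+\ell_n).
\end{equation}
Lastly, the cells $J_n(x_k)$ with $1\leq k\leq q_n$ have disjoint interiors, and together with their neighbours they cover the circle. Therefore, for every $x$,
\begin{equation}\label{sigmaint}
\sum_{k=1}^{q_n}\frac1{\lambda_n(x_k)}\asymp\int_0^1\frac{dy}{\lambda_n(y)^2}\asymp\Sigma_n .
\end{equation}

Call a point \emph{$n$-close} if its distance to $\Z$, measured with $\mu$, is at most $2/q_n$. Such a point has $\|x\|\leq K\ell_n$, and any other point has $\|x\|\geq c\ell_n$.

\begin{lemma}\label{deriv}
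Let $1\leq k\leq q_n$.
\begin{enumerate}
\item For every $x$,
$$Df^k(x)\leq K\,\frac{\lambda_n(x_k)}{\lambda_n(x)}\,\min\Big\{1,\frac{\|x\|+s}{\ell_n+s}\Big\}^{2d}.$$
\item If $\|x_i\|+s\geq\delta\ell_n$ for $0\leq i<k$, then $Df^k(x)\geq c(\delta)\,\lambda_n(x_k)/\lambda_n(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{deriv}]
Only a bounded number of the points $x_0,\dots,x_{k-1}$ are $n$-close. If none of $x_i,\dots,x_{j-1}$ is $n$-close, then Lemmas \ref{cri} and \ref{real} allow us to apply Koebe's principle to $f^{j-i}$ on the union of $J_n(x_i)$ and its neighbours. This gives $Df^{j-i}(x_i)\asymp\lambda_n(x_j)/\lambda_n(x_i)$. If $x_i$ is $n$-close, then \eqref{symbol} gives $\lambda_n(x_{i+1})/\lambda_n(x_i)\asymp(\ell_n+s)^{2d}$. By the chain rule,
$$Df^k(x)\asymp\frac{\lambda_n(x_k)}{\lambda_n(x)}\prod_{\substack{0\leq i<k\\ x_i\ n\text{-close}}}\Big(\frac{\|x_i\|+s}{\ell_n+s}\Big)^{2d},$$
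and both statements follow.
\end{proof}

The map $f^{q_n}-p_n$ sends $J_{n+1}$ onto an adjacent cell of level $n+1$, so its derivative is at least $c$ somewhere on $J_{n+1}$. By Lemma \ref{deriv},
\begin{equation}\label{slow}
\ell_{n+1}+s\geq c\,(\ell_n+s)\qquad\text{for all }n\geq0.
\end{equation}

\begin{lemma}\label{square}
Let
$$E_n=\sup_x\ \sum_{k=0}^{q_n-1}\Big(\frac{\lambda_n(x_k)}{\|x_k\|+\ell_n+s}\Big)^2.$$
Then $E_n\leq K$. If $\ell_n\leq s$, then $E_{n+j}\leq K\gamma^j$ for all $j\geq0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{square}]
Put $r(y)=\|y\|+\ell_n+s$. By \eqref{whitney}, the values of $r$ on a cell are comparable to each other. As in \eqref{sigmaint}, we get $E_n\asymp\int_0^1\lambda_n/r^2$.

Given $y$, let $k\leq n$ be the first level with $\ell_k\leq r(y)$. By \eqref{decay} and \eqref{whitney} we have $\lambda_n(y)\leq K\gamma^{n-k}r(y)$, and by \eqref{slow} we have $\ell_n+s\geq c^{n-k+1}r(y)$. So there is $\nu>0$ such that $\lambda_n\leq K(\ell_n+s)^\nu r^{1-\nu}$, and the integral is bounded. If $\ell_n\leq s$, then $r(y)\asymp\|y\|+s$ at level $n$ and at all later levels, and the second statement follows from \eqref{decay}.
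\end{proof}

\section{Comparison of scalings}\label{scalings}

Let $n_0$ and $L_1$ be large constants, to be fixed in Lemma \ref{onestep}. A level $n$ of an irrational map with core $s$ is \emph{regular} if $n\geq n_0$ and $\ell_n\geq L_1s$. A \emph{word} is a finite non-empty sequence $v=(v_1,\dots,v_N)$ of positive integers. We write $|v|=N$ and
$$\Lambda(v)=\sum_{i=1}^N(1+\log v_i).$$
This section and the next are devoted to the following result.

\begin{lemma}[Key lemma]\label{key}
For every $\tau>0$ there is $K_\tau>0$ with the following property. Let $f$ and $f'$ be irrational maps, with arbitrary cores, and let $v$ be a word of length $N$. Suppose that the levels $n,\dots,n+N-1$ of $f$ and the levels $n',\dots,n'+N-1$ of $f'$ are regular, and that $a_{n+i}=a'_{n'+i}=v_i$ for $1\leq i\leq N$. Then
$$\Big|\log\frac{\ell_{n+N}}{\ell_n}-\log\frac{\ell'_{n'+N}}{\ell'_{n'}}\Big|+\Big|\log\frac{\Sigma_{n+N}}{\Sigma_n}-\log\frac{\Sigma'_{n'+N}}{\Sigma'_{n'}}\Big|\leq\tau\Lambda(v)+K_\tau.$$
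Here primed symbols refer to $f'$.
\end{lemma}

We first show that $\Sigma_{n+m}/\Sigma_n$ can be read from the $n$-th renormalization. For $n\geq2$ and $m\geq1$, consider the intervals $f^j(J_{n+m})$, $1\leq j\leq q_{n+m}$, that lie in $W_n$ modulo $1$. Let $\Sigma_{n,m}$ be the sum of $\ell_n/|I|$ over these intervals $I$. They are the images of $J_{n+m}$ under compositions of the two branches of the return map, and the list of compositions depends only on $a_{n+1},\dots,a_{n+m}$.

\begin{lemma}\label{product}
We have $\Sigma_{n+m}\asymp\Sigma_n\Sigma_{n,m}$, with constants independent of $m$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{product}]
Divide the times $1,\dots,q_{n+m}$ into consecutive \emph{trips}, each ending with a return of $J_{n+m}$ to $W_n$. A \emph{long} trip departs from $J_n$ and has length $q_n$. A \emph{short} trip departs from $J_{n+1}$ and has length $q_{n-1}$.

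By \eqref{slow}, points outside the interior of $W_n$ satisfy $\|x\|+s\geq c\ell_n$. So if a trip ends with the interval $I$, then Lemma \ref{deriv} gives, for every time $j$ of that trip,
$$\frac{|f^j(J_{n+m})|}{\lambda_n(f^j(0))}\asymp\frac{|I|}{\ell_n}\,.$$
By \eqref{sigmaint}, the contribution of the trip to $\Sigma_{n+m}$ is at most $K\Sigma_n\ell_n/|I|$, and for a long trip it is at least $c\Sigma_n\ell_n/|I|$.

It remains to see that the long trips carry a definite part of $\Sigma_{n,m}$. A short trip ends in $J_n\setminus\{0\}$. It is not the last one, because $f^{q_{n+m}}(J_{n+m})$ contains $0$ modulo $1$. So it is followed by a long trip, whose final interval has length at most $K|I|$ by Lemma \ref{deriv}.
\end{proof}

\begin{lemma}\label{onestep}
If $n_0$ and $L_1$ are large enough, then at every regular level $n$ we have $\ell_{n+1}\asymp\ell_n$ and $\Sigma_{n+1}\asymp a_{n+1}^3\Sigma_n$.
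\end{lemma}

\begin{proof}[Proof of Lemma \ref{onestep}]
For large $L_1$, \eqref{slow} gives $\ell_{n+2}\asymp\ell_{n+1}\asymp\ell_n$. Let $a=a_{n+1}$ and $F=f^{q_n}-p_n$. The intervals that define $\Sigma_{n,1}$ are the consecutive cells $V_i=F^i(V_0)$, $0\leq i\leq a$, where $V_0=f^{q_{n-1}}(J_{n+1})-p_{n-1}$. The union $V$ of the first $a$ of them is the closure of $J_n\setminus J_{n+2}$.

Since $0\in V_a$, we have $|V_{a-1}|\asymp|V_a|\asymp\ell_n$. Lemma \ref{deriv}, applied on the half of $J_{n+1}$ away from $0$, gives $|V_0|\geq c\ell_n$.

If $x\in V$, then $\|x_i\|\geq c\ell_n>L_0s$ for $0\leq i<q_n$. By \eqref{negative}, Lemma \ref{deriv} and \eqref{decay},
$$SF(x)=\sum_{i<q_n}Sf(x_i)\,Df^i(x)^2\leq-\frac1{\ell_n^2}+\frac K{\ell_n^2}\sum_{i<q_n}\lambda_n(x_i)^2\leq\frac{-1+K\gamma^n}{\ell_n^2}\,.$$
This is negative when $n_0$ is large. Yoccoz's lemma now gives $\Sigma_{n,1}\asymp a^3$, and we conclude with Lemma \ref{product}.
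\end{proof}

\section{Limits of renormalization}\label{limits}

\begin{lemma}\label{compact}
Let $f_i$ be irrational maps and let $n_i\to\infty$. Suppose that, for each $m\geq1$ and all large $i$, the level $n_i+m-1$ of $f_i$ is regular and $a_{n_i+m}(f_i)=v_m$. Then, along a subsequence, the $n_i$-th renormalizations of $f_i$ converge uniformly to an infinitely renormalizable critical commuting pair with periods $v_1,v_2,\dots$. The convergence holds on neighbourhoods of the two domains.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{compact}]
We drop the index $i$. The hypothesis and \eqref{decay} imply that $s/\ell_n\to0$. Let $V$ be the $\delta\ell_n$-neighbourhood of $J_n$, and put $V_j=f^j(V)$ and $x_j=f^j(0)$.

For $0<j<q_n$ the cell $f^j(J_n)$ misses the interior of $W_n$. By \eqref{whitney} and Lemma \ref{onestep}, its distance to $\Z$ is at least $c(\|x_j\|+\ell_n)$. By Lemma \ref{deriv}, $V_j$ exceeds this cell by at most $K\delta\lambda_n(x_j)$ on each side. We fix $\delta>0$ so small that $V_j$ also has distance at least $c(\|x_j\|+\ell_n)$ from $\Z$.

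For $1\leq j\leq q_n$, let $\phi_j$ be the map $f^{j-1}:V_1\to V_j$, rescaled to a diffeomorphism of $[0,1]$. By Lemma \ref{deriv}, $D\phi_j\asymp1$. For $j<q_n$, let $\psi_j$ be the Schwarzian derivative of $f:V_j\to V_{j+1}$, rescaled in the same way. By \eqref{symbol} and Lemma \ref{square}, for every $k$,
$$\sum_j\|\psi_j\|_{C^k}\leq K_k\sum_j\Big(\frac{\lambda_n(x_j)}{\|x_j\|+\ell_n}\Big)^2\leq K_k .$$
Moreover
$$S\phi_j=\sum_{l=1}^{j-1}(\psi_l\circ\phi_l)\,(D\phi_l)^2,\qquad D^2\big((D\phi_j)^{-1/2}\big)=-\tfrac12\,S\phi_j\cdot(D\phi_j)^{-1/2}.$$
Suppose that all the $\phi_j$ are bounded in $C^k$, with $k\geq1$. The first identity bounds $S\phi_j$ in $C^{k-1}$, and then the second bounds $\phi_j$ in $C^{k+2}$. By induction the $\phi_j$ are bounded in every $C^k$.

Since $\ell_n\to0$ and $s/\ell_n\to0$, a subsequence of the maps $(f(\ell_nx)-f(0))/\ell_n^{2d+1}$ converges locally uniformly to $Ax^{2d+1}$, with $A>0$. Hence, along a subsequence, the first branch of the renormalization converges near $[0,1]$ to a map $\eta(x)=\phi(x^{2d+1})$, where $\phi$ is a $C^\infty$ diffeomorphism. The same argument, with $J_{n+1}$ and $q_{n-1}$ in place of $J_n$ and $q_n$, gives a limit $\xi$ of the second branch. We have $\eta(0)<0$ because $\ell_{n+1}\asymp\ell_n$, and the commutation relation passes to the limit near $0$.

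Finally, for each $m$ we have $\ell_{n+m}\geq c^m\ell_n$ when $i$ is large. So the points whose signs determine the successive periods stay away from $0$ in the limit, and the periods of $(\eta,\xi)$ are $v_1,v_2,\dots$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
For $0\leq k<l\leq N$, let $\mathcal D(k,l)$ be the left-hand side of the inequality in the lemma, written for the passage from the levels $n+k$, $n'+k$ to the levels $n+l$, $n'+l$. Then $\mathcal D$ satisfies the triangle inequality. By Lemma \ref{onestep} there is a constant $K_0$ such that $\mathcal D(k,k+1)\leq K_0$. Put $B=4K_0/\tau$.

\begin{claim}\label{jump}
There is an integer $P$, depending only on $\tau$, with the following property. If $P\leq k\leq N-P$, and if $\log v_{k+m}\leq Bm^2$ for $1\leq m\leq P$, then $\mathcal D(k,k+m)\leq\tau m/2$ for some $1\leq m\leq P$.
\end{claim}

\begin{proof}[Proof of Claim \ref{jump}]
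Otherwise there is a counterexample for every $P$. Let $P\to\infty$. By the bound on the letters, we can pass to a subsequence along which each $v_{k+m}$ is eventually constant. By Lemma \ref{compact} we may also assume that the renormalizations of $f$ and $f'$ at the levels $n+k$ and $n'+k$ converge to two critical commuting pairs with the same periods. By Corollary \ref{bilip} these pairs are bi-Lipschitz conjugate.

Fix $m$. The ratio $\ell_{n+k+m}/\ell_{n+k}$ and the sum $\Sigma_{n+k,m}$ are computed from finitely many intervals whose endpoints lie on the orbit of $0$ under the renormalization. By Lemmas \ref{product} and \ref{onestep}, these intervals do not degenerate in the limit. The conjugacy sends their limits to the limits of the corresponding intervals for $f'$. Using Lemma \ref{product} again, we find that $\limsup_{P\to\infty}\mathcal D(k,k+m)$ is bounded independently of $m$. This is absurd, since it is at least $\tau m/2$.
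\end{proof}

Call $k\in\{0,\dots,N-1\}$ \emph{good} if it satisfies the hypotheses of Claim \ref{jump}. The number of positions that are not good is at most
$$2P+\sum_{m\geq1}\frac{\Lambda(v)}{Bm^2}\leq2P+\frac{2\Lambda(v)}B\,.$$
We go from $0$ to $N$ as follows. From a good position we jump by the amount $m$ given by the claim, and from any other position we advance by one. Adding up,
$$\mathcal D(0,N)\leq\frac{\tau N}2+K_0\Big(2P+\frac{2\Lambda(v)}B\Big)\leq\tau\Lambda(v)+2K_0P.\qedhere$$
\end{proof}

\section{Monotone families}\label{families}

An \emph{admissible family} with core $s$ is a smooth family $f_\omega$ of admissible maps with core $s$, such that $f_{\omega+1}=f_\omega+1$ and $1/M_0\leq\partial_\omega f_\omega\leq M_0$. Its rotation number $\rho(\omega)$ is continuous and non-decreasing. We call $\omega$ an \emph{irrational parameter} if $f_\omega$ is irrational.

\begin{lemma}\label{shadow}
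There are constants $c_*$ and $K_*$ such that the following holds. Let $\omega$ be an irrational parameter, let $n\geq1$, and let $q=q_n$, $\lambda_n$, $\ell_n$ and $\Sigma_n$ refer to $f_\omega$.
\begin{enumerate}
\item If $|t|\Sigma_n\leq c_*$, then $|\rho(\omega+t)-\rho(\omega)|\leq q^{-2}$, and for all $x$
$$|f^q_{\omega+t}(x)-f^q_\omega(x)|\leq K|t|\Sigma_n\lambda_n(x).$$
\item If $|t|\Sigma_n\leq c_*$ and $\ell_n\leq s$, then $|f^q_{\omega+t}(x)-f^q_\omega(x)|\geq c|t|\Sigma_n\lambda_n(x)$ for all $x$.
\item If $|t|\Sigma_n\geq K_*$, then $|\rho(\omega+t)-\rho(\omega)|\geq q^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{shadow}]
We treat $t>0$, the other case being symmetric. Put $f=f_\omega$, $x_k=f^k(x)$ and $y_k=f^k_{\omega+t}(x)$. Then $f[x_k,y_k]\subset[x_{k+1},y_{k+1}]$, so $\mu[x_k,y_k]$ increases with $k$. The interval $Y_j=[f(y_{j-1}),y_j]\subset[x_j,y_j]$ has length comparable to $t$, and
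\begin{equation}\label{telescope}
y_k-x_k=\sum_{j=1}^k|f^{k-j}(Y_j)|.
\end{equation}

Say that $x$ is \emph{shadowed} if $\mu[x_q,y_q]\leq1/q$. For such $x$, combining \eqref{telescope} with Lemma \ref{deriv} and \eqref{sigmaint} gives $y_q-x_q\leq Kt\Sigma_n\lambda_n(x)$. If $\ell_n\leq s$, it also gives $y_q-x_q\geq ct\Sigma_n\lambda_n(x)$.

At the largest $t$ for which $x$ is shadowed, $[x_q,y_q]$ contains a cell, and therefore $t\Sigma_n\geq c_*$ for some constant $c_*$. So if $t\Sigma_n\leq c_*$, then every point is shadowed. In the coordinate that conjugates $f$ to a rotation, $f^q_{\omega+t}$ then moves each point by at most $q\rho(\omega)+1/q$. This proves (1) and (2).

Suppose now that some $x$ is shadowed. There are boundedly many times $i\leq q$ at which $[x_i,y_i]$ contains an $n$-close point. Cut $\{1,\dots,q\}$ after each of these times. By \eqref{sigmaint}, one of the resulting pieces $\{j_0,\dots,k\}$ satisfies $\sum_{j=j_0}^k1/\lambda_n(x_j)\geq c\Sigma_n$. For $j$ in this piece, Lemma \ref{deriv}(2) applies to $f^{k-j}$ on $Y_j$. Thus
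$$K\lambda_n(x_k)\geq y_k-x_k\geq ct\Sigma_n\lambda_n(x_k),$$
and $t\Sigma_n$ is bounded. So if $t\Sigma_n$ is large, no point is shadowed, which proves (3).
\end{proof}

Let $u=(a_1,\dots,a_n)$ be a word. The \emph{tongue} $T(u)$ is the interval of parameters with rotation number $p_n/q_n$. The \emph{cylinder} $C(u)$ is the open interval of parameters whose rotation number lies strictly between
$$\frac{p_n}{q_n}\qquad\text{and}\qquad\frac{p_n+p_{n-1}}{q_n+q_{n-1}}\,.$$
It is adjacent to $T(u)$. The irrational parameters in $C(u)$ are those whose continued fraction begins with $u$, and they accumulate at both ends of $C(u)$. Choose a parameter $\omega_u$ with rotation number $[a_1,\dots,a_n,1,1,\dots]$, and let $\lambda_u$, $\ell(u)$ and $\Sigma(u)$ be the quantities $\lambda_n$, $\ell_n$ and $\Sigma_n$ of $f_{\omega_u}$.

\begin{lemma}\label{constant}
For every irrational parameter in $C(u)$ we have $\lambda_n\asymp\lambda_u$. In particular $\ell_n\asymp\ell(u)$ and $\Sigma_n\asymp\Sigma(u)$.
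\end{lemma}

\begin{proof}[Proof of Lemma \ref{constant}]
Let $f<f'$ correspond to two irrational parameters in $C(u)$. Put $q=q_n$, $x_k=f^k(0)$ and $y_k=(f')^k(0)$. No parameter of $C(u)$ has a periodic orbit of period at most $2q$. So, by the intermediate value theorem, $[x_k,y_k]$ contains no integer for $1\leq k\leq2q$.

For $1\leq k\leq q$ it follows that $[x_k,y_k]$ contains none of the points $f^{-j}(0)$, $0\leq j<q$, modulo $1$. Hence $\mu[x_k,y_k]\leq2/q$, and each point of the circle lies in boundedly many of these intervals. The numbers of points $x_k$ and of points $y_k$ in any arc $I$ therefore differ by a bounded amount, and so $|\mu(I)-\mu'(I)|\leq K/q$. Lemma \ref{real}, applied to both maps, gives $\lambda_n\asymp\lambda_n'$. The claim about $\Sigma_n$ follows from \eqref{sigmaint}.
\end{proof}

Together with \eqref{decay} and \eqref{boundedstep}, this shows that
\begin{equation}\label{append}
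\ell(uv)\leq K\gamma^{|v|}\ell(u),\qquad\text{and}\qquad\Sigma(ua)\leq K(A)\,\Sigma(u)\quad\text{for a letter }a\leq A.
\end{equation}

\begin{prop}\label{lengths}
For every word $u$ we have $|C(u)|\asymp1/\Sigma(u)$ and $|T(u)|\leq K/\Sigma(u)$. If $s=0$, then also $|T(u)|\geq c/\Sigma(u)$, and $\sum_{|u|=n}|C(u)|\leq K\gamma^n$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{lengths}]
On $C(u)\cup T(u)$ the rotation number varies by less than $q_n^{-2}$. So both upper bounds follow from Lemma \ref{shadow}(3).

Next apply Lemma \ref{shadow}(1) at $\omega_u$ and at level $n+3$, where $\Sigma_{n+3}\asymp\Sigma(u)$. If $|t|\leq c/\Sigma(u)$, the rotation number changes by at most $q_{n+3}^{-2}\leq1/(4q_{n+1}q_{n+2})$. This is less than its distance to $p_n/q_n$ and to $p_{n+1}/q_{n+1}$. Hence $|C(u)|\geq c/\Sigma(u)$.

Let $s=0$, and let $\omega^*\in T(u)$ be the parameter with $f^{q_n}_{\omega^*}(0)=p_n$. For an irrational parameter $\omega\in C(u)$ we have $|f_\omega^{q_n}(0)-p_n|=\ell_{n+1}\geq c\ell_n$ by \eqref{slow}. By Lemma \ref{shadow}(1), $|\omega-\omega^*|\geq c/\Sigma(u)$. Letting $\omega$ tend to $T(u)$ gives the lower bound for $|T(u)|$.

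In particular $|T(u2)|\geq c|C(u)|$. This tongue lies in $C(u)$ and misses all the cylinders $C(ua)$, which gives the last statement.
\end{proof}

\section{Quasi-periodicity}\label{quasi}

\begin{prop}\label{kam}
There is $c_1>0$ such that, in an admissible family with core $s>0$, the irrational parameters occupy a proportion at least $c$ of every cylinder $C(u)$ with $\ell(u)\leq c_1s$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{kam}]
By Lemma \ref{constant} and \eqref{decay}, we can choose $c_1$ so that $\ell_m\leq s$ for all $m\geq|u|$ and all irrational parameters in $C(u)$.

\begin{claim}\label{thin}
If $w=uv$ and $|v|=j$, then $|T(w)|\leq K\gamma^j|C(w)|$.
\end{claim}

\begin{proof}[Proof of Claim \ref{thin}]
By Proposition \ref{lengths} we may assume that $j$ is large. Let $m=|w|$ and $F_\omega=f_\omega^{q_m}-p_m$. For an irrational parameter $\omega\in C(w)$, we get from \eqref{symbol} and Lemmas \ref{deriv}, \ref{square} and \ref{constant} that
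$$DF_\omega\asymp1\qquad\text{and}\qquad|SF_\omega|\leq KE_m/\lambda_w^2\leq K\gamma^j/\lambda_w^2 .$$
These bounds pass to the common endpoint $\omega_*$ of $C(w)$ and $T(w)$.

Let $F=F_{\omega_*}$. It has fixed points, and $F-\id$ does not change sign, so $DF=1$ at all of them. Let $\Delta$ be the interval between two neighbouring points of a periodic orbit of $f_{\omega_*}$. It is a limit of cells of level $m$, so $|\Delta|\asymp\lambda_w$ on $\Delta$. The function $\psi=(DF)^{-1/2}$ equals $1$ at both ends of $\Delta$, and
$$|D^2\psi|=\tfrac12|SF|\,\psi\leq K\gamma^j/|\Delta|^2.$$
Thus $|\psi-1|\leq K\gamma^j$, and therefore $|F-\id|\leq K\gamma^j\lambda_w$ everywhere.

The estimate of Lemma \ref{shadow}(2) also passes to $\omega_*$. It shows that for $t=\pm K'\gamma^j/\Sigma(w)$, with a suitable constant $K'$, the map $F_{\omega_*+t}$ has no fixed point. Hence $|T(w)|\leq2K'\gamma^j/\Sigma(w)$.
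\end{proof}

Let $u'$ be $u$ followed by $j_0$ letters equal to $1$. Every parameter of $C(u')$ with rational rotation number lies in a tongue $T(u'v)$. Cylinders of words of equal length are disjoint, so by Claim \ref{thin} these tongues have total length at most $K\sum_{j>j_0}\gamma^j|C(u')|$. For a suitable constant $j_0$ this is less than $|C(u')|/2$. Finally $|C(u')|\geq c|C(u)|$, by \eqref{append} and Proposition \ref{lengths}.
\end{proof}

\section{Chaos}\label{secchaos}

Fix an unfolding. For small $\eps<0$ put $G_\omega=f_{\omega,\eps}$ and $s=|\eps|^{1/2d}$. We study $G_\omega$ through a family of diffeomorphisms obtained by removing its fold.

\subsection{The auxiliary family}
Let $P(x)=x^{2d+1}-(2d+1)x$, which has a local maximum at $-1$. Let $A=A(\omega)$ be the leading coefficient of $f_{\omega,0}$ at $0$, as in Definition \ref{defunf}, and let $B=B(\omega)$ be the value of $\partial_\eps Df_{\omega,\eps}(0)$ at $\eps=0$. Define $\sigma=\sigma(\omega)\asymp s$ by $(2d+1)A\sigma^{2d}=B|\eps|$. By Taylor's formula,
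\begin{equation}\label{fold}
\frac{G_\omega(\sigma x)-G_\omega(0)}{A\sigma^{2d+1}}\longrightarrow P(x)\qquad\text{as }\eps\to0^-,
\end{equation}
in $C^1$ on compact sets and uniformly in $\omega$.

Choose $x_*\in(1,2)$ with $0<P(x_*)<P(-1)$. Choose an odd $C^\infty$ function $\chi$, supported in $[-x_*,x_*]$ and non-negative on $[0,x_*]$, such that $D(P+\chi)>0$. For instance, on $x\geq0$ one obtains $P+\chi$ by rounding off the corner of $\max\{P(x),\delta x\}$, for a small $\delta>0$. The \emph{auxiliary family} is given by
$$f_\omega(x)=G_\omega(x)+A\sigma^{2d+1}\chi(x/\sigma)\qquad\text{for }|x|\leq1/2.$$

It is an admissible family with core $s$, for data independent of $\eps$. Indeed, the lower bound for $Df_\omega$ follows from $|DG_\omega-Df_{\omega,0}|\leq Ks^{2d}$ where $\|x\|/s$ is large, and from \eqref{fold} where it is bounded. The other conditions are immediate. In this section, cylinders and tongues are those of the auxiliary family.

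Modulo $1$, we have $f_\omega(x)>G_\omega(x)$ only for $0<x<x_*\sigma$. For these $x$, \eqref{fold} gives $f_\omega(x)\leq G_\omega(x_*\sigma)<G_\omega(-\sigma)\leq G^+_\omega(0)$. Together with the symmetric statement, this shows that
\begin{equation}\label{sandwich}
G^-_\omega\leq f_\omega\leq G^+_\omega,\qquad G^-_\omega(0)\leq f_\omega(-\sigma),\qquad G^+_\omega(0)\geq f_\omega(\sigma).
\end{equation}
In particular $\rho(f_\omega)$ belongs to the rotation interval of $G_\omega$.

\subsection{Small and large scales}

\begin{prop}\label{chaos}
There is $c_2>0$ such that if $|u|=n$ and $\ell(u)\leq c_2s$, then for every $\omega\in C(u)$ the rotation interval of $G_\omega$ contains both $p_{n-1}/q_{n-1}$ and $p_n/q_n$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{chaos}]
Let $p/q$ be the larger of the two fractions, and let $z(\omega)=f_\omega^{-q}(p)$. For irrational parameters in $C(u)$ we have $|z(\omega)|\leq K\ell(u)$, by Lemmas \ref{real} and \ref{constant}. Since $z$ is monotone, this holds on all of $C(u)$. So $z(\omega)\leq\sigma$ if $c_2$ is small, and by \eqref{sandwich}
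$$(G^+_\omega)^q(0)\geq f_\omega^{q-1}\big(G^+_\omega(0)\big)\geq f^q_\omega\big(z(\omega)\big)=p.$$
Hence $\rho(G^+_\omega)\geq p/q$. In the same way $\rho(G^-_\omega)$ is at most the smaller fraction.
\end{proof}

\begin{prop}\label{locked}
There is $L_2>0$ such that if $\ell(u)\geq L_2s$ and $\omega\in T(u)$, then every orbit of $G_\omega$ converges to a periodic orbit with rotation number $\rho(f_\omega)$. In particular $G_\omega$ has zero entropy.
\end{prop}

\begin{proof}[Proof of Proposition \ref{locked}]
We drop $\omega$, and put $n=|u|$, $q=q_n$ and $F=f^q-p_n$. A periodic orbit of $f$ cuts the circle into $q$ \emph{gaps}, which $f$ permutes cyclically.

Applying Lemma \ref{cri}(1) to the iterate that sends a given gap to the shortest one, we see that adjacent gaps have comparable lengths. We then argue as in Lemma \ref{deriv}. There are boundedly many times at which the image of a gap, together with its neighbours, meets $\Z$. Between these times we use Koebe's principle, and at these times we use \eqref{symbol}. The result is
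\begin{equation}\label{gaps}
Df^k\leq K\,|f^k(\Delta)|/|\Delta|\qquad\text{on each gap $\Delta$, for }0\leq k\leq q.
\end{equation}

Let $\Delta_0$ be a gap containing $0$. The point $f^{q_{n-1}}(0)-p_{n-1}$ lies in an adjacent gap. Its absolute value increases as the parameter moves from $\omega_u$ into $T(u)$, because the rotation number moves away from $p_{n-1}/q_{n-1}$. Hence $|\Delta_0|\geq c\ell(u)\geq cL_2s$.

Let $e=2\sigma$ and $U_j=[-je,je]$. Then $G=f$ outside $U_1+\Z$, and $G(U_1)\subset f(U_2)$. For large $L_2$ the interval $U_4$ lies in the union of $\Delta_0$ and its neighbours. On $U_4$ both $Df$ and $|DG|$ are at most $Ks^{2d}$, while on $f(U_4)$ we have $Df^{q-1}\leq K|\Delta_0|^{-2d}$ by \eqref{gaps}. So for large $L_2$, both $F$ and $f^{q-1}\circ G$ have derivative at most $1/8$ in absolute value on $U_4$.

Suppose first that $f$ has a periodic point $a\in U_3$, and use its orbit to define the gaps. For $0\leq k<q$, \eqref{gaps} shows that $f^k(U_4)$ is a neighbourhood of $f^k(a)$ occupying a fraction at most $K/L_2$ of each adjacent gap. So for $0<k<q$ it misses $U_1+\Z$, and $G^q=f^{q-1}\circ G$ on $U_4$. Moreover $F(U_4)\subset[a-e,a+e]\subset U_4$. Thus $G^q-p_n$ is a contraction of $U_4$ into itself, and every orbit that enters $U_1$ converges to a periodic orbit with rotation number $p_n/q$.

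Suppose next that $U_3$ lies in a component $V$ of the complement of the periodic points of $f$. Then $V,\dots,f^{q-1}(V)$ are disjoint on the circle, and we may assume that $F>\id$ on $V$, the other case being symmetric. We have $F(-2e)\geq F(3e)-5e/8>e$. So an orbit of $G$ that enters $U_1$ comes back to $V$ on the right of $U_1$, and never enters $U_1$ again.

In both cases, the remaining orbits are eventually orbits of the homeomorphism $f$, and converge to periodic orbits of $f$. All ergodic invariant measures of $G$ are therefore periodic, and the entropy vanishes by the variational principle.
\end{proof}

\section{The critical exponent}\label{exponent}

In this section we prove Theorem \ref{thmA}.

\subsection{Definition of the exponent}
Fix a \emph{reference family}: the critical line $\eps=0$ of some unfolding of criticality $2d+1$. We choose the data of Section \ref{bounds} so as to accommodate it as well as the unfolding under study. Let $u_0$ be the word made of $n_0$ letters equal to $1$. For a word $v$ put
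$$r(v)=\ell(u_0v)\qquad\text{and}\qquad m(v)=1/\Sigma(u_0v),$$
both computed in the reference family. For this family all levels $n\geq n_0$ are regular. By \eqref{decay}, Lemma \ref{onestep} and Proposition \ref{lengths}, words of length $N$ satisfy
\begin{equation}\label{crude}
c^N\leq r(v)\leq K\gamma^N,\qquad K^{-N}\leq m(v)\prod_{i=1}^Nv_i^3\leq K^N,\qquad\sum_{|v|=N}m(v)\leq K\gamma^N.
\end{equation}

Suppose that the levels $n,\dots,n+N-1$ of an irrational map are regular, and let $v=(a_{n+1},\dots,a_{n+N})$. The key lemma gives, after enlarging $K_\tau$,
\begin{equation}\label{compare}
\Big|\log\frac{\ell_{n+N}}{\ell_n\,r(v)}\Big|+\Big|\log\frac{\Sigma_{n+N}\,m(v)}{\Sigma_n}\Big|\leq\tau\Lambda(v)+K_\tau.
\end{equation}

We define
$$Z(y,\tau)=\sum_vm(v)\,r(v)^{-y}e^{\tau\Lambda(v)},\qquad y_*=\sup\{y:Z(y,0)<\infty\},\qquad\beta=\frac{y_*}{2d}\,.$$
Note that $s^{y_*}=|\eps|^\beta$.

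\begin{lemma}\label{series}
We have $0<y_*<\infty$, and for each $y<y_*$ there is $\tau>0$ with $Z(y,\tau)<\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{series}]
The first and last estimates of \eqref{crude} give $y_*>0$. The words $(1,\dots,1)$ alone give $y_*<\infty$. Since $\sum a^{-2}<\infty$, \eqref{crude} also gives $Z(y_0,1)<\infty$ for some negative $y_0$. By H\"older's inequality, the set where $Z$ is finite is convex. Interpolating between $(y_0,1)$ and $(y',0)$, with $y<y'<y_*$, proves the last statement.
\end{proof}

\begin{lemma}\label{blocks}
Let $y>y_*$. There is $B>0$ such that, for infinitely many positive integers $t$, one can find a set $\mathcal V$ of words of equal length with
$$\sum_{v\in\mathcal V}m(v)\geq e^{-yt},\qquad\text{and}\qquad e^{-t-1}<r(v)\leq e^{-t},\quad\Lambda(v)\leq Bt\quad\text{for all }v\in\mathcal V.$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{blocks}]
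Let $\mathcal V_t$ be the set of words with $e^{-t-1}<r(v)\leq e^{-t}$. By \eqref{crude} their lengths are at most $K(t+1)$, and $\sum_{\mathcal V_t}m(v)e^{\Lambda(v)}\leq e^{K(t+1)}$.

Take $y'\in(y_*,y)$. Since $Z(y',0)=\infty$, there are infinitely many $t$ for which $\sum_{\mathcal V_t}m(v)\geq t^{-2}e^{-y't}$. The words with $\Lambda(v)>Bt$ contribute at most $e^{K(t+1)-Bt}$, which is less than half of this when $B$ is large. Among the remaining words we keep those of the length that contributes most.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
We work with the admissible family $f_{\omega,\eps}$ if $\eps>0$, and with the auxiliary family if $\eps<0$. The parameters with $\rho(\omega)\in(0,1]$ form a fundamental domain for $\R/\Z$. Fix $L\geq L_2$ so large that $\ell(u)\geq Ls$ implies $\ell_{|u|}\geq L_1s$ for all irrational parameters in $C(u)$.

\begin{proof}[Proof of the upper bounds]
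Call a word $u$ \emph{terminal} if $\ell(u)<Ls$, while $\ell(u')\geq Ls$ for every proper prefix $u'$ of $u$. Let $X$ be the union of $C(u)\cup T(u)$ over all terminal words. By \eqref{decay}, $X$ contains all the irrational parameters.

Any other parameter lies in a tongue $T(w)$, where either $w=(1)$ or the last letter of $w$ is at least $2$. This tongue is contained in the cylinder of every proper prefix of $w$. So if the parameter is not in $X$, then $\ell(w)\geq Ls$, and for $\eps<0$ Proposition \ref{locked} applies to it. It is therefore enough to prove that $|X|\leq K_y\,s^y$ for each $y\in(0,y_*)$.

Let $s$ be small. By \eqref{slow} we have $\ell_n\geq c$ for $n\leq n_0$, so a terminal word can be written as $u=u'v$ with $|u'|=n_0$. For $f_{\omega_u}$ the levels $n_0,\dots,|u|-1$ are regular. By \eqref{compare}, Lemma \ref{constant} and Proposition \ref{lengths},
$$|C(u)\cup T(u)|\leq K'_\tau\,|C(u')|\,m(v)\,e^{\tau\Lambda(v)}\qquad\text{and}\qquad1\leq K'_\tau\,s\,r(v)^{-1}e^{\tau\Lambda(v)}.$$
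Multiply the first inequality by the $y$-th power of the second, and sum over the terminal words. Since $\sum_{|u'|=n_0}|C(u')|\leq1$, we obtain
$$|X|\leq(K'_\tau)^{1+y}\,Z\big(y,(1+y)\tau\big)\,s^y.$$
By Lemma \ref{series} the right-hand side is finite for small $\tau$.
\end{proof}

\begin{proof}[Proof of the lower bounds]
Fix $y>y_*$ and $\delta\in(0,1/3)$. Let $B$ be given by Lemma \ref{blocks} and put $\tau=\delta/(2B)$. Fix $t$ and $\mathcal V$ as in that lemma, with $t$ so large that $\tau Bt+K_\tau+1\leq\delta t$. Constants written $K_t$ may depend on these choices, but not on $s$. For small $s$ let
$$k=\Big\lfloor\frac{\log(1/s)}{(1+2\delta)t}\Big\rfloor,$$
and consider the words $u=u_0v^{(1)}\cdots v^{(k)}$ with $v^{(i)}\in\mathcal V$. Their cylinders are disjoint.

We claim that the levels $n_0,\dots,|u|$ of $f_{\omega_u}$ are regular. By \eqref{compare}, crossing a block $v^{(i)}$ of regular levels multiplies $\ell_n$ by a factor between $e^{-(1+\delta)t}$ and $e^{-(1-\delta)t}$. So if the preceding blocks are regular, a block begins with
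$$\ell_n\geq c\,e^{-(1+\delta)kt}\geq c\,s^{(1+\delta)/(1+2\delta)}.$$
Within the block, $\ell_n+s$ drops at most by a factor $K_t$, by \eqref{slow}. For small $s$ the block is therefore regular, and the claim follows by induction.

Applying \eqref{compare} to each block, we now get
$$\ell(u)\leq Ke^{-(1-\delta)kt}\leq K_t\,s^{1-3\delta}\qquad\text{and}\qquad|C(u)|\geq c\,e^{-\delta kt}\prod_{i=1}^km(v^{(i)}).$$
By \eqref{append}, after appending at most $K\delta\log(1/s)+K_t$ letters equal to $1$, we obtain a word $\widetilde u$ with $\ell(\widetilde u)\leq\min\{c_1,c_2\}\,s$ and $|C(\widetilde u)|\geq s^{K\delta}|C(u)|/K_t$. If $\eps>0$, a definite proportion of $C(\widetilde u)$ lies in $Q(\eps)$, by Proposition \ref{kam}. If $\eps<0$, all of it lies in $R(\eps)$, by Proposition \ref{chaos}. Summing over $u$, we find that the set in question has measure at least
$$\frac{s^{K\delta}}{K_t}\,e^{-\delta kt}\Big(\sum_{v\in\mathcal V}m(v)\Big)^k\geq\frac{s^{K\delta}}{K_t}\,e^{-(y+\delta)kt}\geq\frac{s^{y+(K+1)\delta}}{K_t}\,.$$
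Here $K$ does not depend on $y$ or $\delta$. Letting $s\to0$, and then $\delta\to0$ and $y\to y_*$, gives the lower bounds.
\end{proof}

This proves the three statements of Theorem \ref{thmA} for the given unfolding. Given two unfoldings of the same criticality, we can choose the data of Section \ref{bounds} to accommodate both, and use the same reference family. They therefore have the same exponent, and Theorem \ref{thmA} is proved.

\begin{coro}\label{formula}
On the critical line of any unfolding of criticality $2d+1$,
$$\beta(d)=\sup\Big\{b:\ \sum_u|T(u)|\,\ell(u)^{-2db}<\infty\Big\}.$$
\end{coro}

\begin{proof}[Proof of Corollary \ref{formula}]
Take this critical line as the reference family. By Proposition \ref{lengths}, the terms with $u=u_0v$ have sum comparable to $Z(2db,0)$, so the series diverges for $b>\beta$. Let $0<b<\beta$. The words of length at most $n_0$ contribute a finite amount. By \eqref{compare}, the others contribute at most a constant times $Z(2db,(1+2db)\tau)$, which is finite for small $\tau$.
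\end{proof}

\section{Irrational tongues}\label{tongues}

\begin{proof}[Proof of Theorem \ref{thmB}]
The partial quotients of $\theta$ are eventually periodic, and in this proof the constants may depend on $\theta$. Let $u_k$ be the word formed by the first $k$ of them. The set
$$\Omega_\theta(\eps)=\{\omega:\rho(G^-_\omega)\leq\theta\leq\rho(G^+_\omega)\}$$
is an interval, by monotonicity. Let $f$ be a member of the auxiliary family with rotation number $\theta$. Let $n=n(\eps)$ be the largest integer such that $\ell(u_k)\geq Ls$ for all $k\leq n$. Then $n\to\infty$ as $\eps\to0^-$, the levels $n_0,\dots,n$ of $f$ are regular, and $\ell_n\asymp s$.

Consecutive convergents lie on opposite sides of $\theta$. So by Proposition \ref{chaos}, $\Omega_\theta(\eps)$ contains $C(u_{n+j})$ for some bounded $j$. By Proposition \ref{locked} it misses $T(u_{n-1})$ and $T(u_n)$, and is therefore contained in $C(u_{n-1})$. By \eqref{append} and Proposition \ref{lengths},
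$$|\Omega_\theta(\eps)|\asymp1/\Sigma_n,\qquad\text{while}\qquad|\eps|\asymp\ell_n^{2d}.$$

Let $v$ be the repeating block of partial quotients, and let $v^N$ be its $N$-fold repetition. Applying \eqref{compare} to consecutive copies of $v^N$, we get
$$\limsup_{\eps\to0^-}\Big(\Big|\frac{\log\ell_n}n-\frac{\log r(v^N)}{N|v|}\Big|+\Big|\frac{\log\Sigma_n}n+\frac{\log m(v^N)}{N|v|}\Big|\Big)\leq\tau\Lambda(v)+\frac{K_\tau}N\,.$$
The right-hand side can be made arbitrarily small. Hence $\frac1n\log(1/\ell_n)$ and $\frac1n\log\Sigma_n$ converge, and their limits are determined by $v$ and the reference family. Both limits are positive by \eqref{decay}. Therefore
$$\kappa=\lim_{\eps\to0^-}\frac{\log\Sigma_n}{2d\,\log(1/\ell_n)}$$
exists and is positive. As in the proof of Theorem \ref{thmA}, it is the same for any two unfoldings of criticality $2d+1$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{cri}}\label{app}

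We follow \'Swi\c{a}tek's argument \cite{swiatek}, treating the core separately.

\begin{proof}[Proof of Lemma \ref{cri}]
Put $T_i=f^i(T)$, and fix a small constant $\delta_0>0$. Call $T_i$ \emph{exceptional} if $|T_i|\geq\delta_0$, or if its closure contains a point with $\|x\|=L_0s$. The number of exceptional intervals is bounded in terms of $A$.

Suppose that $T_i$ is not exceptional. If it lies in the region $\|x\|>L_0s$, then $Sf\leq2K^2$ on $T_i$ for some constant $K$, by \eqref{negative}. Let $h(x)=\tan(K(x-x_0))$, with $x_0\in T_i$. Then $Sh=2K^2$, so $f\circ h^{-1}$ has non-positive Schwarzian derivative. As $\delta_0$ is small, $\log Dh$ varies by at most $K|T_i|$ on $T_i$. Hence $f$ multiplies the cross-ratio by at least $e^{-2K|T_i|}$.

If instead $T_i$ lies in the region $\|x\|<L_0s$, then $\log Df$ varies by at most $K|T_i|/s$ on $T_i$, by \eqref{symbol}. So $f$ multiplies the cross-ratio by at least $e^{-2K|T_i|/s}$.

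The same lower bounds hold for the distortion of $1+\Cr$. The intervals of the first kind have total length at most $A$, and those of the second kind at most $2AL_0s$. So the product of all these factors is bounded below.

It remains to treat a single exceptional step, on a configuration that we again call $T=L\cup M\cup R$. For an interval $I$ put $\|I\|=s+\max_{x\in I}\|x\|$. By \eqref{symbol} we have $|f(I)|/|I|\asymp\|I\|^{2d}$. Up to constants, $f$ therefore multiplies $1+\Cr$ and $\Cr$ by
$$\Big(\frac{\|L\cup M\|\,\|M\cup R\|}{\|L\|\,\|R\|}\Big)^{2d}\qquad\text{and}\qquad\Big(\frac{\|M\|\,\|T\|}{\|L\|\,\|R\|}\Big)^{2d}$$
respectively. The first quantity is at least $1$, which proves (1). If $T$ does not meet $\Z$, then $\|x\|$ is concave on $T$, and so $\|M\|\geq\min\{\|L\|,\|R\|\}$. Then the second quantity is also at least $1$, which proves (2).
\end{proof}

\end{document}
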